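# Sharp asymptotics for Gaussian persistence and pursuit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a continuous centred stationary Gaussian process whose covariance satisfies $|r(t)|\le C(1+|t|)^{-\beta}$ and $\int r>0$. We prove that if $\beta>2$, then
$$P(X\ge 0\text{ on }[0,T])\sim Ke^{-\theta T},\qquad K,\theta\in(0,\infty).$$
No Markov property, smoothness or positivity of correlations is assumed. The threshold is exact: the conclusion fails whenever $r(t)\asymp(1+|t|)^{-\beta}$ with $1<\beta\le2$. The theorem extends to vector processes and moving barriers. It follows that the capture time in fractional Brownian pursuit has tail $KT^{-\gamma}(1+O(T^{-\delta}))$, for every Hurst index and every number of pursuers.

## 1. Introduction

### 1.1 Previous results

Let $B_0,\dots,B_n$ be independent fractional Brownian motions (FBMs) with index $H\in(0,1)$. Given head starts $a_i>0$, the capture time is
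$$\tau_n=\inf\{t\ge0:\ B_i(t)-B_0(t)\ge a_i\text{ for some }1\le i\le n\}.$$
For $H=1/2$, DeBlassie [4] proved $P(\tau_n>T)\sim KT^{-\gamma_n}$ by spectral methods. For general $H$, Li and Shao [10] obtained $P(\tau_n>T)=T^{-\gamma_{n,H}+o(1)}$.

Molchan [13] studied the probability $p_{T,n}$ that one stationary Gaussian particle, with covariance $r_0$, leads $n$ others throughout $[0,T]$. He proved $-\log p_{T,n}\sim T\log n/\int r_0$ in a joint limit $T,n\to\infty$, which gave the constant conjectured by Li and Shao. His hypotheses include that the leader's spectral density is maximal at $0$. He used a joint limit because the limit in $T$ alone might not exist when correlations change sign.

The underlying question goes back to Slepian [16]: how does the probability $p(T)$ that a stationary Gaussian process stays positive on $[0,T]$ decay? See [2] for a survey. The best previous results known to me are these.

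* Feldheim, Feldheim and Mukherjee [5] proved $p(T)=e^{-\theta T+o(T)}$ under a mild condition on the spectrum at the origin.
* A constant prefactor is known in cases with Markov or integrable structure. The main non-Markov example is the sech covariance, treated through Pfaffians by FitzGerald, Tribe and Zaboronski [7].
* Feng and Muirhead [6] raised the problem of finding $\log p(T)$ and $\log(-p'(T))$ up to $o(1)$. They suggested pure exponential behaviour for every decay exponent $\beta>1$, and described a proof as "very challenging".
* For a single FBM, Molchan [12] proved $P(B\le1\text{ on }[0,T])=T^{H-1+o(1)}$. Mönch [14] recently obtained $(K+o(1))T^{H-1}$ for $H<1/2$, using total positivity properties of that range. For $H>1/2$, the bounds of [1] differ by a power of $\log T$.

### 1.2 New results

Let $X=(X_1,\dots,X_n)$ be a centred stationary Gaussian process on $\mathbb R$ with continuous paths. Put $r_{ij}(t)=EX_i(t)X_j(0)$. We assume:

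**(D)** $|r_{ij}(t)|\le C(1+|t|)^{-\beta}$ for some $\beta\in(1,3)$.

Faster decay implies (D) for every $\beta<3$. Under (D) we have $r(t)=\int e^{\mathrm i\lambda t}f(\lambda)\,d\lambda$ with a continuous matrix density $f$. We also assume:

**(P)** $f(\lambda)\succeq cJ$ near $\lambda=0$, where $c>0$ and $J$ is the all-ones matrix.

Here $\preceq$ is the order of quadratic forms. For $n=1$, (P) says just that $\int r>0$. A further condition, which is optional, improves the error term:

**(E)** $X$ is the image under a constant matrix of finitely many independent scalar stationary Gaussian processes. Each has an exponentially decaying covariance, and its spectral density $g$ has no zeros and bounded $g'/g$ in some strip around $\mathbb R$.

A *barrier* is a function $u:\mathbb R\to[-\infty,\infty)^n$ that is bounded above. Inequalities between vectors are coordinatewise. We call $u$ *admissible with limit* $v\in\mathbb R^n$ if:

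* $u(t)-v=O(t^{1-\beta})$ as $t\to+\infty$, and
* $u(t)\le-c|t|$ for some $c>0$ and all sufficiently negative $t$.

The basic example is $u=v$ on $[0,\infty)$ and $u=-\infty$ elsewhere. Put
$$\varepsilon(T)=T^{2-\beta}(\log T)^{\beta-1}.$$

**Theorem 1.** *Assume (D) and (P). For each $v\in\mathbb R^n$ there is $\theta=\theta(v)\in(0,\infty)$ such that the following hold as $T\to\infty$.*

*(a) If $\beta>2$, then for every admissible barrier $u$ with limit $v$ there is $K_u\in(0,\infty)$ with*
$$P\big(X\ge u\text{ on }(-\infty,T]\big)=K_u\,e^{-\theta T}\big(1+O(\varepsilon(T))\big).$$
*In particular, $P(X\ge v\text{ on }[0,T])\sim Ke^{-\theta T}$.*

*(b) If moreover (E) holds and $u(t)\to v$ exponentially fast, the relative error is $O(e^{-cT})$ for some $c>0$.*

*(c) If $\beta\le2$, then $\log P(X\ge v\text{ on }[0,T])=-\theta T+O(T^{2-\beta}\log^2T)$.*

The condition $\beta>2$ cannot be weakened.

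**Theorem 2.** *Let $n=1$, $v=0$ and $c(1+|t|)^{-\beta}\le r(t)\le C(1+|t|)^{-\beta}$ with $1<\beta\le2$. Then $p(T)=P(X\ge0\text{ on }[0,T])$ satisfies, for some $c',C'>0$,*
$$e^{\theta T}p(T)\le C'\exp\Big(-c'\int_1^Tt^{1-\beta}dt\Big)\longrightarrow0 .$$

Together with Theorem 1(c), this gives $e^{\theta T}p(T)=\exp(-T^{2-\beta+o(1)})$ for $1<\beta<2$.

**Theorem 3.** *For all $H\in(0,1)$, $n\ge1$ and $a_1,\dots,a_n>0$, there are $K,\delta>0$ such that*
$$P(\tau_n>T)=K\,T^{-\gamma_{n,H}}\big(1+O(T^{-\delta})\big).$$
*In particular, $P(B\le1\text{ on }[0,T])=K_HT^{H-1}(1+O(T^{-\delta}))$ for FBM of every index $H$. Asymptotics of the same form, with their own exponents, hold for integrated FBM and for the Riemann–Liouville processes $\int_0^t(t-s)^{H-1/2}dW_s$, $H>0$.*

**Theorem 4.** *Let $\xi_0,\xi_1,\dots$ be independent continuous centred stationary Gaussian processes of unit variance. Suppose their covariances $r_i$ come from a finite set and satisfy (D), and that $d_0=\int r_0>0$. Let $p_{T,n}=P(\xi_0\ge\max_{1\le i\le n}\xi_i\text{ on }[0,T])$. Then $\gamma_n=-\lim_TT^{-1}\log p_{T,n}$ exists for each $n$, and*
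$$\gamma_n=\frac{\log n}{d_0}+O(\sqrt{\log n}),\qquad n\to\infty.$$
*If $\beta>2$, then $p_{T,n}\sim K_ne^{-\gamma_nT}$ for each $n$.*

Thus the spectral maximum condition of [13] is not needed to identify the leadership exponent.

**Corollary 5.** *(a) In the setting of Theorem 1(a), the finite-dimensional distributions of $X$ conditioned on $\{X\ge u\text{ on }(-\infty,T]\}$ converge as $T\to\infty$.*

*(b) Let $X$ be scalar and $C^2$, with $\beta>2$ and $\int r>0$. Then $-p'(T)\sim K\theta e^{-\theta T}$. Suppose also that $r$ decays faster than every power, and let $L_R$ be the longest gap between zeros that starts in $[0,R]$. Then $\theta L_R-\log(2K\theta R)$ converges in law to a standard Gumbel variable.*

So the asymptotics suggested in [6] hold, with a constant prefactor, for $\beta>2$. By Theorem 2 they fail for $1<\beta\le2$. We do not compute $\theta$ or $K$.

### 1.3 Method

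We prove an approximate Markov property: given survival on a long interval, survival to its left and survival to its right are almost independent (Proposition 10). There are two steps.

First, the conditioned law is log-concave. We combine the Helffer–Sjöstrand formula [8] with conjugation by exponential weights, in the manner of Combes and Thomas [3]. This gives decorrelation when the covariance is stable under such conjugation.

Second, *every* covariance becomes stable after multiplication by a suitable slowly decaying kernel. A quantitative form of Slepian's inequality bounds the cost of this multiplication by $O(\varepsilon(T))$.

We use the standard Gaussian tools freely: the inequalities of Slepian, Sudakov–Fernique and Borell–TIS, Gaussian concentration, and the Cameron–Martin formula [9, 11]. We also use Royen's theorem [15] that symmetric convex sets are positively correlated under a centred Gaussian measure. Recall that for a centred Gaussian $Y$, a symmetric set $B$, and $h$ of Cameron–Martin norm $\|h\|$,
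$$P(Y\in B+h)\ge e^{-\|h\|^2/2}P(Y\in B).\tag{1}$$

## 2. Finite-dimensional estimates

Let $Y=(Y_s)_{s\in S}$ be a centred Gaussian vector with invertible covariance matrix $R$. For $u\in\mathbb R^S$ define
$$\Phi(u)=\log P(Y\ge u),\qquad \ell=-\nabla\Phi,\qquad M=-\nabla^2\Phi,\qquad \nu=e^{-\Phi}\nabla^2e^{\Phi}=\ell\ell^{\top}-M .$$
Write $\|x\|_R^2=x^\top Rx$, and likewise $\|x\|_M$. We need three facts.

**(F1)** $\ell\ge0$, $M\succeq0$, and $\nu_{ss'}\ge0$ for $s\ne s'$.

Indeed, $\Phi$ is decreasing, and it is concave by Prékopa's theorem. The mixed derivative $\partial_s\partial_{s'}e^\Phi$ is the integral of the density over a face of the orthant.

**(F2)** $E[Y\mid Y\ge u]=R\ell$ and $\operatorname{Cov}(Y\mid Y\ge u)=R-RMR$. In particular, $M\preceq R^{-1}$.

This follows by differentiating $\log E[e^{x\cdot Y};Y\ge u]=\frac12\|x\|_R^2+\Phi(u-Rx)$ at $x=0$.

**(F3)** If $R$ depends smoothly on a parameter $\tau$, then $\partial_\tau\Phi=\frac12\operatorname{tr}(\dot R\nu)$.

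This is the heat equation for the Gaussian density, as in the proof of Slepian's inequality.

For the rest of this section, each $s\in S$ carries a time $t_s$, and all these times lie in an interval of length $10T$. Put $\hat x(\lambda)=\sum_sx_se^{\mathrm i\lambda t_s}$. We assume, for some $m,\kappa,b>0$:

**(V1)** $E\max_{s:\,t_s\in I}|Y_s|\le m$ for every interval $I$ of length one.

**(V2)** $\|x\|_R^2\ge\kappa\int_{-b}^b|\hat x(\lambda)|^2d\lambda$ for all $x\in\mathbb R^S$.

Fix $U\ge0$. The constants below, and the meaning of "$T$ large", depend only on $m,\kappa,b,U$. In particular they do not depend on $|S|$.

**Lemma 6.** *For $T\ge1$ and $u\le U$, each of $-\Phi(u)$, $\sum_s\ell_s$, $\|\ell\|_R^2$ and $\operatorname{tr}(RM)$ is at most $CT$.*

*Proof.* Translate time so that $|t_s|\le5T$. Let $\delta=\min(b,1/(5T))$ and
$$h_s=\delta^{-1}\int_{-\delta}^{\delta}e^{\mathrm i\lambda t_s}d\lambda=\frac{2\sin\delta t_s}{\delta t_s}\ge1 .$$
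By Cauchy–Schwarz and (V2), $(x\cdot h)^2\le2(\kappa\delta)^{-1}\|x\|_R^2$ for all $x$. Hence $h^\top R^{-1}h\le CT$. By (V1), Markov's inequality and Royen's theorem, $P(\max_s|Y_s|\le2m)\ge2^{-10T-1}$. Applying (1) with the shift $(U+2m)h$ gives $-\Phi(u)\le CT$.

Concavity, and this bound with $U+1$ in place of $U$, give $\sum_s\ell_s\le\Phi(u)-\Phi(u+\mathbf 1)\le CT$.

By (F2) and Jensen's inequality,
$$\|\ell\|_R^2\le\log E[e^{\ell\cdot Y}\mid Y\ge u]\le\tfrac12\|\ell\|_R^2-\Phi(u).$$
So $\|\ell\|_R^2\le CT$.

Finally, replacing $R$ by $\tau R$ turns $\Phi(u)$ into $\Phi(u/\sqrt\tau)$. Thus (F3) gives $\operatorname{tr}(R\nu)=u\cdot\ell$, that is, $\operatorname{tr}(RM)=\|\ell\|_R^2-u\cdot\ell$. By concavity, $-u\cdot\ell\le\Phi(u)-\Phi(0)\le CT$. ∎

**Lemma 7 (quantitative Slepian inequality).** *Suppose that $R_\tau=(1-\tau)R_0+\tau R_1$ is invertible and satisfies (V1) and (V2) for $0\le\tau\le1$. Let $k\ge0$ be an even, continuous, integrable function with $k(0)=0$, whose Fourier transform is supported in $[-b,b]$. If $|(R_1-R_0)_{ss'}|\le k(t_s-t_{s'})$ for all $s,s'$, then for $T\ge1$ and $u\le U$,*
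$$|\Phi_{R_1}(u)-\Phi_{R_0}(u)|\le CT\,\|k\|_{L^1}.$$

*Proof.* Let $\mathbf k$ be the matrix $(k(t_s-t_{s'}))$. Fourier inversion and (V2) give $\pm\mathbf k\preceq C\|k\|_{L^1}R_\tau$. Both $\mathbf k$ and $R_1-R_0$ vanish on the diagonal, and $\nu$ is nonnegative off the diagonal. So by (F3),
$$2|\partial_\tau\Phi|\le\operatorname{tr}(\mathbf k\nu)=\ell^\top\mathbf k\ell-\operatorname{tr}(\mathbf kM)\le C\|k\|_{L^1}\big(\|\ell\|_{R_\tau}^2+\operatorname{tr}(R_\tau M)\big).$$
Apply Lemma 6 and integrate over $\tau$. ∎

For $\eta>0$ let $\Omega=\operatorname{diag}(e^{\eta t_s})$. Call $R$ **$\eta$-stable** if
$$|x^\top(\Omega R\Omega^{-1}-R)y|\le\tfrac12\|x\|_R\|y\|_R\qquad\text{for all }x,y\in\mathbb R^S.\tag{2}$$
This property is preserved when a positive multiple of the identity is added to $R$.

**Lemma 8.** *If $R$ is $\eta$-stable, then at every $u\in\mathbb R^S$,*
$$|x^\top\Omega M\Omega^{-1}y|\le2\|x\|_M\|y\|_M\qquad\text{for all }x,y\in\mathbb R^S.$$

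*Proof.* Put $Q=R^{-1}$ and $V_j(z)=\log(1+e^{-jz})+z^2/(2j)$. Let $\mu_j$ be the probability measure on $\mathbb R^S$ with density proportional to $e^{-\mathcal V}$, where
$$\mathcal V(w)=\tfrac12w^\top Qw+\sum_sV_j(w_s-u_s).$$
We have $e^{-V_j}\le1$ and $e^{-V_j}\to1_{(0,\infty)}$ almost everywhere. So the covariance matrix $\Sigma_j$ of $\mu_j$ tends to $\operatorname{Cov}(Y\mid Y\ge u)$. By (F2), $M_j:=Q-Q\Sigma_jQ\to M$. It suffices to prove the inequality for $M_j$.

Let $\mathcal L=-\Delta+\nabla\mathcal V\cdot\nabla$, a nonnegative self-adjoint operator on $L^2(\mu_j)$. Let it act coordinatewise on $\mathcal H=L^2(\mu_j;\mathbb R^S)$. The potential $\mathcal V$ is smooth, and its Hessian is bounded and uniformly positive definite. The Helffer–Sjöstrand formula states that
$$\operatorname{Cov}_{\mu_j}(F_1,F_2)=\langle\nabla F_1,(\mathcal L+\nabla^2\mathcal V)^{-1}\nabla F_2\rangle_{\mathcal H}.$$
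We use it for linear functions, identifying vectors with constant elements of $\mathcal H$:
$$x^\top\Sigma_jy=\langle x,(A+Q)^{-1}y\rangle,\qquad A=\bigoplus_{s\in S}\big(\mathcal L+V_j''(w_s-u_s)\big).$$

Since $V_j''\ge1/j$, the operator $A^{-1}$ is bounded and positive. It acts on each coordinate separately, so it commutes with $\Omega$. Put $G=R+A^{-1}\succeq R$. The resolvent identity $A^{-1}-(A+Q)^{-1}=A^{-1}Q(A+Q)^{-1}$ shows that $G^{-1}=Q-Q(A+Q)^{-1}Q$. Hence
$$x^\top M_jy=\langle x,G^{-1}y\rangle .$$

Now $\Omega G\Omega^{-1}=G+D$, where $D=\Omega R\Omega^{-1}-R$. By (2), Cauchy–Schwarz and $R\preceq G$, the operator $N=G^{-1/2}DG^{-1/2}$ has norm at most $1/2$. Therefore
$$|x^\top\Omega M_j\Omega^{-1}y|=|\langle G^{-1/2}x,(I+N)^{-1}G^{-1/2}y\rangle|\le2\|x\|_{M_j}\|y\|_{M_j}.\qquad∎$$

Now partition $S=S_1\cup S_2\cup S_3$, with $t_s\le0$ on $S_1$ and $t_s\ge T$ on $S_3$. Let $A_i=\{Y_s\ge u_s\text{ for all }s\in S_i\}$ and
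$$\Delta(R)=\log\frac{P(A_1\cap A_2\cap A_3)\,P(A_2)}{P(A_1\cap A_2)\,P(A_2\cap A_3)} .$$

**Lemma 9.** *If $R$ is $\eta$-stable, $u\le U$ and $T$ is large, then $|\Delta(R)|\le CT^2e^{-\eta T/2}+Ce^{-T}$.*

*Proof.* Let $\phi=1_{S_1}$, $\psi=1_{S_3}$, $\phi'=\Omega\phi$ and $\psi'=e^{\eta T}\Omega^{-1}\psi$. All four vectors have entries in $[0,1]$. For $x,y,x',y'\ge0$ set
$$g(x,y,x',y')=\Phi(u-x\phi-y\psi-x'\phi'-y'\psi').$$
By Lemma 6, the first derivatives of $g$ lie in $[0,CT]$. Since $\psi^\top M\phi=e^{-\eta T}\psi'^\top\Omega M\Omega^{-1}\phi'$, Lemma 8 gives
$$|g_{xy}|\le e^{-\eta T}\big(\|\phi'\|_M^2+\|\psi'\|_M^2\big)=-e^{-\eta T}(g_{x'x'}+g_{y'y'}).\tag{3}$$

Let $\Lambda(x',y')=\int_0^T\!\int_0^Tg_{xy}\,dx\,dy$, and let $\bar\Lambda$ be its average over $[0,\delta]^2$. We have $\int_0^\delta(-g_{x'x'})\,dx'\le CT$, and likewise for $y'$. So (3) gives $|\bar\Lambda|\le CT^3e^{-\eta T}/\delta$.

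Also, $\Lambda$ is an alternating sum of four values of $g$, so $|\Lambda(0,0)-\bar\Lambda|\le CT\delta$. The choice $\delta=Te^{-\eta T/2}$ yields $|\Lambda(0,0)|\le CT^2e^{-\eta T/2}$.

The quantity $\Lambda(0,0)$ differs from $\Delta(R)$ only in that the constraints on $S_1$ and $S_3$ are lowered by $T$ instead of being removed. This changes each of the four probabilities by at most $P(\min_sY_s<U-T)$, which is at most $e^{-cT^2}$ by (V1) and Borell–TIS. Each probability is at least $e^{-CT}$ by Lemma 6. Hence $|\Delta(R)-\Lambda(0,0)|\le Ce^{-T}$. ∎

## 3. The approximate Markov property

Assume (D) and (P), and write $F_u(I)=\log P(X\ge u\text{ on }I)$. Constants now depend only on $U$ and the law of $X$.

**Proposition 10.** *Let $T$ be large and let $u\le U$ be a barrier. If $t_1\le t_2<t_3\le t_4$, $t_3-t_2\ge T$ and $t_4-t_1\le10T$, then*
$$\big|F_u[t_1,t_4]+F_u[t_2,t_3]-F_u[t_1,t_3]-F_u[t_2,t_4]\big|\le C\varepsilon(T).\tag{4}$$
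*Under (E), the right side can be replaced by $Ce^{-cT}$. Moreover, if $|I|\le10T$, $h$ is bounded on $I$ and $u+h\le U$ there, then*
$$F_u(I)\ge-CT,\qquad|F_{u+h}(I)-F_u(I)|\le CT\sup_I|h|.\tag{5}$$

*Proof.* **Reduction to finite sets.** Translate so that $t_2=0$. Each event involved is an intersection of closed subsets of the separable space of continuous paths, so it equals a countable subintersection. It therefore suffices to prove the bounds uniformly over finite sets $S$ of pairs $s=(t_s,i_s)$ at which the barrier is finite. For (4), let $S_1=\{t_s<t_2\}$ and $S_3=\{t_s>t_3\}$.

Write $X_s=X_{i_s}(t_s)$, and let $R_0$ be the covariance matrix of $(X_s)$. To ensure invertibility, we apply Section 2 after adding $\zeta I$ to every covariance matrix, and then let $\zeta\downarrow0$ with $S$ fixed. This preserves (V2) and (2). For small $\zeta$ it increases $m$ by at most $1$. The orthant probabilities converge, because (P) makes every variance positive.

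**A tapered covariance.** Let
$$q(t)=(1+|t|)e^{-|t|}=\int e^{\mathrm i\lambda t}\hat q(\lambda)\,d\lambda,\qquad\hat q(\lambda)=\tfrac2\pi(1+\lambda^2)^{-2}.$$
Note that $0\le1-q(t)\le\min(1,t^2/2)$. For $L\ge1$ put
$$(R_1)_{ss'}=(R_0)_{ss'}\,q\big((t_s-t_{s'})/L\big),\qquad R_\tau=(1-\tau)R_0+\tau R_1 .$$

**Step 1: (V1) and (V2) hold uniformly in $S$, $L$ and $\tau\in[0,1]$.** Under $R_\tau$ the variances are unchanged. An increment of the $i$th component over time $t$ has variance at most $2(r_{ii}(0)-r_{ii}(t))+r_{ii}(0)t^2$. This is the increment variance of $X_i(t)+\sqrt{r_{ii}(0)}\,tZ$, with $Z$ an independent standard normal. So Sudakov–Fernique gives (V1).

Choose $b$ such that $f\succeq cJ$ on $[-2b,2b]$. The spectral density of $r(t)q(t/L)$ is $\int f(\lambda-\mu/L)\hat q(\mu)\,d\mu$. For $|\lambda|\le b$ it is $\succeq cJ\int_{-b}^b\hat q$. This gives (V2).

In particular, (5) follows from the first two bounds of Lemma 6.

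**Step 2: $R_1$ is $\eta$-stable with $\eta=1/(10L)$.** For real $\lambda$,
$$\left|\frac{1+(\lambda+\mathrm i/10)^2}{1+\lambda^2}-1\right|\le0.11 ,$$
and hence $|\hat q(\lambda+\mathrm i/10)-\hat q(\lambda)|\le\frac12\hat q(\lambda)$. Also $e^{t/10}q(t)=\int e^{\mathrm i\lambda t}\hat q(\lambda+\mathrm i/10)\,d\lambda$.

Put $Z_x(\lambda)=\sum_sx_se^{\mathrm i\lambda t_s/L}X_s$. Then
$$\|x\|_{R_1}^2=\int\hat q(\lambda)\,E|Z_x(\lambda)|^2d\lambda$$
and
$$x^\top(\Omega R_1\Omega^{-1}-R_1)y=\int\big(\hat q(\lambda+\mathrm i/10)-\hat q(\lambda)\big)\,E\big[Z_x(\lambda)\overline{Z_y(\lambda)}\big]\,d\lambda .$$
Cauchy–Schwarz gives (2).

**Step 3: the cost of tapering.** Let $w(t)=(1+|t|)^{-\beta}(L^2+t^2)^{-1}$. By (D), an entry of $R_1-R_0$ with time difference $t$ is at most $Ct^2w(t)$ in absolute value.

Fix a nonzero even Schwartz function $\chi\ge0$ whose Fourier transform is supported in $[-b,b]$. For all $t,y$ and $L\ge1$,
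$$(1+|y|)^{-\beta-2}\le w(t-y)/w(t)\le(1+|y|)^{\beta+2}.$$
Hence $cw\le w*\chi\le Cw$, uniformly in $L$.

Multiplication by $t^2$ does not enlarge the support of a Fourier transform. So $k(t)=C't^2(w*\chi)(t)$, with $C'$ large, satisfies the hypotheses of Lemma 7. Since $1<\beta<3$,
$$\|k\|_{L^1}\le CL^{-2}\int_0^Lt^{2-\beta}dt+C\int_L^\infty t^{-\beta}dt\le CL^{1-\beta}.$$
Applying Lemma 7 to each of the four index sets gives $|\Delta(R_0)-\Delta(R_1)|\le CTL^{1-\beta}$.

**Step 4: conclusion.** Take $L=T/(80\log T)$, so that $e^{-\eta T/2}=T^{-4}$. Lemma 9 and Steps 2 and 3 give
$$|\Delta(R_0)|\le CT^{-2}+CTL^{1-\beta}\le C\varepsilon(T).$$

Under (E), no tapering is needed. Each of the scalar spectral densities satisfies $|g(\lambda+\mathrm i\eta)/g(\lambda)-1|\le e^{C\eta}-1\le\frac12$ for a fixed small $\eta$. The computation of Step 2, with $g$ in place of $\hat q$ and summed over the independent processes, shows that $R_0$ itself is $\eta$-stable. Lemma 9 then gives $|\Delta(R_0)|\le Ce^{-cT}$. ∎

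Taking $h$ in (5) to be a constant tending to $0$ shows that $\{X>u\text{ on }I\}$ and $\{X\ge u\text{ on }I\}$ differ by a null set. This holds for compact intervals, and hence for all intervals.

## 4. Proof of Theorem 1

**Constant barriers.** Let $F(T)=F_v[0,T]$. Fix a large $T$ and put
$$\psi(x)=F(T+x)-F(T)-\frac{x}{3T}\big(F(4T)-F(T)\big).$$
Then $\psi(3T)=0$. Stationarity and (4), applied to $(-x,0,T,T+y)$, give
$$|\psi(x+y)-\psi(x)-\psi(y)|\le C\varepsilon(T),\qquad x,y\in[0,3T].$$

For $x\in[0,3T]$, let $x^*=2x$ if $2x\le3T$, and $x^*=2x-3T$ otherwise. Using the last inequality at most twice gives $|2\psi(x)-\psi(x^*)|\le2C\varepsilon(T)$. Since $\psi$ is bounded on $[0,3T]$, taking suprema yields $\sup_{[0,3T]}|\psi|\le2C\varepsilon(T)$.

With $T=2^j$ we obtain numbers $c_j,\theta_j$ such that
$$F(x)=c_j-\theta_jx+O(\varepsilon(2^j)),\qquad 2^j\le x\le2^{j+2}.$$
Comparing $j$ with $j+1$ at $x=2^{j+1}$ and $x=2^{j+2}$ gives
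$$|\theta_{j+1}-\theta_j|\le C2^{-j}\varepsilon(2^j),\qquad|c_{j+1}-c_j|\le C\varepsilon(2^j).$$
Since $\beta>1$, the $\theta_j$ converge to some $\theta$, and $|\theta_j-\theta|\le C2^{-j}\varepsilon(2^j)$.

If $\beta\le2$, then $|c_j|\le C2^{j(2-\beta)}j^2$, which proves the estimate in (c). If $\beta>2$, the $c_j$ converge, and
$$F(T)=c_\infty-\theta T+O(\varepsilon(T)).\tag{6}$$

**Positivity of $\theta$.** Let $\sigma^2=r_{11}(0)$ and $\delta\in(0,1)$. By (D), for large $d$ the covariance matrix of $(X_1(jd))_{j=1}^N$ has spectrum in $[(1-\delta)\sigma^2,(1+\delta)\sigma^2]$ for every $N$. Comparing densities gives
$$e^{F(Nd)}\le\Big[\Big(\frac{1+\delta}{1-\delta}\Big)^{1/2}P\big(\sigma\sqrt{1+\delta}\,Z\ge v_1\big)\Big]^N,$$
with $Z$ standard normal. The bracket is less than $1$ for small $\delta$. Hence $\theta>0$.

**Admissible barriers.** Let $\beta>2$, $G(T)=F_u(-\infty,T]$ and $T\le T'\le2T$, with $T$ large. By Borell–TIS and admissibility, the constraint fails somewhere on $(-\infty,-T)$ with probability at most $Ce^{-cT^2}$. By the first bound in (5),
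$$G(T')=F_u[-T,T']+O(e^{-T}).$$
Apply (4) at scale $T/2$ to $(-T,T/2,T,T')$. This gives
$$G(T')-G(T)=F_u[T/2,T']-F_u[T/2,T]+O(\varepsilon(T)).$$
By (5), replacing $u$ with $v$ on the right costs $O(T\cdot T^{1-\beta})$. Then (6) yields
$$G(T')+\theta T'=G(T)+\theta T+O(\varepsilon(T)).$$
Summing over dyadic scales, $G(T)+\theta T$ converges to a finite limit with error $O(\varepsilon(T))$. This proves (a).

Under the hypotheses of (b), every error term above is $O(e^{-cT})$. ∎

## 5. Proof of Theorem 2

Let $N\ge1$ be an integer. Let $S_+\subset(0,N]$ be a finite set containing $1,\dots,N$, and let $S=S_+\cup(-S_+)$. The covariance matrix $R$ of $X|_S$ is invertible, because $X$ has a spectral density.

Let $R_0$ be obtained from $R$ by setting the entries between $S_+$ and $-S_+$ to zero. Put $R_\tau=(1-\tau)R_0+\tau R$. We use (F1)–(F3) for a vector $Y$ with covariance $R_\tau$, at $u=0$. They give
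$$\partial_\tau\Phi=\sum_{s,t\in S_+}r(s+t)\,\nu_{-s,t}\ge0 .$$
We bound this from below for $\tau\le1/2$, with constants independent of $N$ and $S$.

All correlations are nonnegative, so Slepian's inequality gives $P(Y_j\ge x\mid Y\ge0)\ge P(Y_j\ge x)$. By (F2), $(R_\tau\ell)_j\ge EY_j^+=c>0$. Reflection symmetry gives $\ell_{-s}=\ell_s$. Also $r(j+s)\le Cr(j-s)$ for $j,s>0$. Hence
$$\sum_{s\in S_+}r(j-s)\,\ell_s\ge c,\qquad j=1,\dots,N.\tag{7}$$

Let $\rho(t)=(1+|t|)^{-\beta}$, and for $s,t\in S_+$ define
$$k(s,t)=\sum_{i,j=1}^Nr(s-i)\,\rho(i+j)\,r(t-j).$$
Since $\sum_{j\in\mathbb Z}\rho(x-j)\rho(j-y)\le C\rho(x-y)$, we have $k(s,t)\le Cr(s+t)$. As $\nu_{-s,t}\ge0$,
$$C\,\partial_\tau\Phi\ge\sum_{s,t\in S_+}k(s,t)\,\ell_s\ell_t-\sum_{s,t\in S_+}k(s,t)\,M_{-s,t}.\tag{8}$$
By (7), the first sum is at least $c\sum_{i,j=1}^N\rho(i+j)\ge c\int_1^Nt^{1-\beta}dt$.

For the second sum, write $\rho(t)=\int_0^\infty e^{-zt}\pi(dz)$ for $t\ge0$, where $\pi(dz)=z^{\beta-1}e^{-z}dz/\Gamma(\beta)$. Let $w_z^\pm\in\mathbb R^S$ have entry $e^{-zj}$ at $\pm j$ for $1\le j\le N$, and zero elsewhere. The second sum equals
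$$\int(R_0w_z^-)^\top M\,(R_0w_z^+)\,\pi(dz).$$
Since $R_\tau\succeq\frac12R_0$, we have $0\preceq M\preceq2R_0^{-1}$. So the integrand has absolute value at most
$$2\|w_z^+\|_{R_0}^2\le C\sum_{j\ge1}e^{-2zj}\le C/z .$$
This is $\pi$-integrable because $\beta>1$. The second sum in (8) is therefore bounded.

Integrate over $\tau$, and let $S_+$ increase to a dense subset of $(0,N]$. We obtain
$$\log p(2N)-2\log p(N)\ge c\int_1^Nt^{1-\beta}dt-C.$$
By Slepian's inequality $p$ is supermultiplicative, so $p(2N)\le e^{-2\theta N}$. This proves the theorem for integer $T$. The general case follows since $p$ is decreasing. ∎

## 6. Applications

### Proof of Theorem 3

Let $Z$ be a continuous centred Gaussian process in $\mathbb R^n$, self-similar with index $\alpha>0$. Its Lamperti transform $X(s)=e^{-\alpha s}Z(e^s)$ is stationary. For $a\in(0,\infty)^n$,
$$\{Z>-a\text{ on }[0,T]\}=\{X(s)>-ae^{-\alpha s}\text{ for all }s\le\log T\}.$$
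This barrier is admissible and tends to $0$ exponentially fast. If $X$ satisfies (E) and (P), Theorem 1(b) therefore gives the probability $KT^{-\theta}(1+O(T^{-\delta}))$.

It remains to check these conditions. The Lamperti transform of FBM has covariance
$$\cosh(Ht)-\tfrac12|2\sinh(t/2)|^{2H}=O\big(e^{-\min(H,1-H)|t|}\big).$$
Its spectral density is (see [13])
$$g_H(\lambda)=c_H\cosh(\pi\lambda)\,\Gamma(-H+\mathrm i\lambda)\,\Gamma(-H-\mathrm i\lambda).$$
For real $a\notin\{0,-1,-2,\dots\}$, the function $\Gamma(a+\mathrm iz)\Gamma(a-\mathrm iz)$ has no zeros or poles in a narrow strip around $\mathbb R$. Its logarithmic derivative is bounded there. Indeed, $(\Gamma'/\Gamma)(a\pm\mathrm iz)=\log(1+|z|)+O(1)$ in that strip, and the two terms enter with opposite signs. The factor $\cosh\pi z$ has the same properties. So $g_H$ is as required in (E).

For pursuit, take $Z_i=B_0-B_i$. Then (E) holds. The spectral matrix is $g_H(J+I)$, so (P) holds too. The exponent is $\gamma_{n,H}$ by definition. For $n=1$ it equals $1-H$ by [12], since $(B_0-B_1)/\sqrt2$ is an FBM.

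For integrated FBM, the Lamperti transform is the convolution of the preceding scalar process with $e^{-(1+H)s}1_{s>0}$. Its spectral density is $g_H(\lambda)/((1+H)^2+\lambda^2)$.

For the Riemann–Liouville process, it is the convolution of white noise with $e^{-s/2}(1-e^{-s})^{H-1/2}1_{s>0}$. Its spectral density is proportional to $|\Gamma(\frac12+\mathrm i\lambda)/\Gamma(1+H+\mathrm i\lambda)|^2$.

Both processes satisfy (E) and (P). ∎

### Proof of Theorem 4

The process $X_i=\xi_0-\xi_i$ has spectral matrix $f_0J+\operatorname{diag}(f_i)\succeq f_0J$, and $f_0(0)=d_0/2\pi>0$. So Theorem 1 gives everything except the growth of $\gamma_n$.

**Upper bound on $\gamma_n$.** Let $m=\max_iE\sup_{[0,1]}|\xi_i|$ and $a=m+\sqrt{2\log2n}$. By Borell–TIS and Royen's theorem, all $n$ pursuers stay in $[-a,a]$ on $[0,T]$ with probability at least $(1-\frac1{2n})^{n\lceil T\rceil}\ge2^{-\lceil T\rceil}$. Likewise $P(\sup_{[0,T]}|\xi_0|\le2m)\ge2^{-\lceil T\rceil}$.

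Given $\delta>0$, choose $D$ independent of $T$ such that
$$h(t)=\frac{1+\delta}{d_0}\int_{-D}^{T+D}r_0(t-s)\,ds\ge1\qquad\text{on }[0,T].$$
Its squared Cameron–Martin norm is
$$(1+\delta)^2d_0^{-2}\operatorname{Var}\int_{-D}^{T+D}\xi_0\ \sim\ (1+\delta)^2T/d_0 .$$
Apply (1) with the shift $(a+2m)h$ to bound $P(\xi_0\ge a\text{ on }[0,T])$ from below. Letting $T\to\infty$ and then $\delta\to0$ gives
$$\gamma_n\le\frac{(a+2m)^2}{2d_0}+2\log2=\frac{\log n}{d_0}+O(\sqrt{\log n}).$$

**Lower bound on $\gamma_n$.** Form $k=\lceil\log^2n\rceil$ disjoint groups of $N=\lfloor n/k\rfloor$ pursuers. Let $W_j$ be the integral over $[0,T]$ of the maximum of group $j$. Then $EW_j=Te_N$, where $e_N=\sqrt{2\log n}+O(1)$ is the expected maximum of $N$ independent standard normals.

The covariance operators on $L^2[0,T]$ have norm at most $C_0=\max_i\|r_i\|_{L^1}$. Hence $W_j$ is $\sqrt{C_0T}$-Lipschitz in the Cameron–Martin norm. Gaussian concentration gives $P(W_j\le T(e_N-1))\le e^{-T/(2C_0)}$.

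The $W_j$ are independent, and leadership implies $\int_0^T\xi_0\ge\max_jW_j$. So
$$p_{T,n}\le e^{-kT/(2C_0)}+P\Big(\int_0^T\xi_0\ge T(e_N-1)\Big).$$
Since $\operatorname{Var}\int_0^T\xi_0\sim d_0T$, for large $n$ we get
$$\gamma_n\ge\min\Big\{\frac k{2C_0},\ \frac{(e_N-1)^2}{2d_0}\Big\}=\frac{\log n}{d_0}-O(\sqrt{\log n}).\qquad∎$$

### Proof of Corollary 5

(a) Let $\xi$ be a finite linear combination of values of $X$, and put $h(t)=E[\xi X(t)]$. By (D), $u-h$ is admissible with the same limit $v$. The Cameron–Martin formula and Theorem 1(a) give
$$E\big[e^{\xi}\,\big|\,X\ge u\text{ on }(-\infty,T]\big]\longrightarrow e^{E\xi^2/2}K_{u-h}/K_u .$$
So all finite-dimensional moment generating functions converge everywhere to finite limits. This implies convergence in law.

(b) The function $p$ is convex and differentiable [6, Section 2]. For $h>0$,
$$\frac{p(T)-p(T+h)}h\le-p'(T)\le\frac{p(T-h)-p(T)}h .$$
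Divide by $p(T)\sim Ke^{-\theta T}$, let $T\to\infty$, and then let $h\to0$. This gives $-p'(T)\sim K\theta e^{-\theta T}$.

For a $C^2$ process with superpolynomially decaying covariance and $\int r\ne0$, the main theorem of [6] implies that $-\log(-2p'(L_R))-\log R$ converges in law to a standard Gumbel variable, and that $L_R\to\infty$ in probability. Substituting the asymptotics of $p'$ completes the proof. ∎

## References

1. F. Aurzada, N. Guillotin-Plantard, F. Pène, Persistence probabilities for stationary increment processes, *Stochastic Process. Appl.* 128 (2018).
2. A. J. Bray, S. N. Majumdar, G. Schehr, Persistence and first-passage properties in non-equilibrium systems, *Adv. Phys.* 62 (2013).
3. J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, *Comm. Math. Phys.* 34 (1973).
4. R. D. DeBlassie, Exit times from cones in $\mathbb R^n$ of Brownian motion, *Probab. Theory Related Fields* 74 (1987).
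5. N. Feldheim, O. Feldheim, S. Mukherjee, Persistence and ball exponents for Gaussian stationary processes, arXiv:2112.04820.
6. R. Feng, S. Muirhead, Poisson approximation of the largest gaps between zeros of a stationary Gaussian process, arXiv:2605.22146.
7. W. FitzGerald, R. Tribe, O. Zaboronski, Asymptotic expansions for a class of Fredholm Pfaffians and interacting particle systems, arXiv:2107.14504.
8. B. Helffer, J. Sjöstrand, On the correlation for Kac-like models in the convex case, *J. Stat. Phys.* 74 (1994).
9. M. Ledoux, M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
10. W. V. Li, Q.-M. Shao, A normal comparison inequality and its applications, *Probab. Theory Related Fields* 122 (2002); Lower tail probabilities for Gaussian processes, *Ann. Probab.* 32 (2004).
11. M. Lifshits, *Gaussian Random Functions*, Kluwer, 1995.
12. G. Molchan, Maximum of a fractional Brownian motion: probabilities of small values, *Comm. Math. Phys.* 205 (1999).
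13. G. Molchan, Leadership exponent in the pursuit problem for 1-D random particles, arXiv:2003.01550.
14. C. Mönch, Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion, arXiv:2607.21374.
15. T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, *Far East J. Theor. Stat.* 48 (2014).
16. D. Slepian, The one-sided barrier problem for Gaussian noise, *Bell System Tech. J.* 41 (1962).
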